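\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\EXP}{\mathbf{EXPTIME}}
\newcommand{\PSPACE}{\mathbf{PSPACE}}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\codim}{codim}

\title[The complexity of conditional independence inference]{The graphoid axioms and Shannon's inequalities\\ are complete for exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{conditional independence, implication problem, semigraphoid, graphoid, polymatroid, Shannon-type inequality, alternation}

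\begin{document}

\begin{abstract}
We encode alternating polynomial-space machines into conditional independence
statements. Acceptance yields a derivation from the semigraphoid axioms, and
rejection yields a counterexample made of linear maps over any prescribed field.
Hence every sound calculus of conditional independence which includes these
axioms is EXPTIME-hard. We prove EXPTIME-completeness for the implication
problems of semigraphoids, graphoids and structural imsets, for recognizing
Shannon-type information inequalities, for submodular extension and for the
polymatroid bound of database theory. In contrast, implication for regular
Gaussians with a single consequent is complete for the universal theory of the
reals, which answers a question of Boege.
\end{abstract}

\maketitle

\section{Introduction}

Conditional independence (CI) obeys a short list of formal rules, which were
isolated by Dawid \cite{Dawid} and turned into the \emph{semigraphoid} and
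\emph{graphoid} axioms by Pearl and Paz \cite{PearlPaz}. They are the logical
foundation of graphical models. They are not complete, and no decidable
calculus can be: Li \cite{Li} and K\"uhne and Yashfe \cite{KY} proved that CI
implication for discrete random variables is undecidable. In practice one
therefore relies on sound but incomplete methods. One is to close the given
statements under the axioms. Another is linear programming over the cone of
submodular functions, which underlies both Studen\'y's structural imsets
\cite{Studeny,BHLS} and Yeung's framework for proving information inequalities
\cite{Yeung}. Both methods use tables whose size is exponential in the number
of random variables, even when the input is short.

Whether these tables can be avoided has, to our knowledge, remained open.
Polynomial algorithms exist for marginal and for saturated statements
\cite{GPP,GP}. Stable independence \cite{NVG} and inequalities for normal
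polymatroids \cite{Hannula} lead to $\mathbf{coNP}$-complete problems. Mat\'u\v s
\cite{MatusLengths} showed that semigraphoid derivations can be exponentially
long in the number of variables, which does not exclude other algorithms.
The same linear program appears in the extension problem for submodular
functions \cite{SV,BhaskarKumar} and in the polymatroid bound on the size of
database joins \cite{ANS}, whose complexity is listed as open in \cite{Ngo}.

For regular Gaussian distributions the exact problem is understood. Boege
\cite{Boege} simulated ruler constructions by CI constraints and proved that
deciding Gaussian inference rules is equivalent to the existential theory of
the reals. In particular it is possible in polynomial space \cite{Canny}. His
rules have disjunctions of many consequents, and he asked whether their number
can be bounded.

This article determines the complexity of the general-purpose methods. In
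Section~\ref{sec:encoding} we simulate alternating machines by CI statements,
storing the tape in the conditioning set. Section~\ref{sec:hard} deduces that
semigraphoid implication and structural implication are $\EXP$-complete, and
that every sound strengthening of the semigraphoid axioms is $\EXP$-hard. It
also proves $\EXP$-completeness for unconditional Shannon-type inequalities,
submodular extension and the polymatroid bound. By the time hierarchy theorem,
none of these problems has a polynomial-time algorithm; no complexity
assumption is needed. Section~\ref{sec:graphoids} proves $\EXP$-completeness in
the presence of the intersection and composition axioms, by a second encoding.
Section~\ref{sec:gauss} answers Boege's question: one consequent suffices.
Thus, unless $\PSPACE=\EXP$, reasoning about Gaussians by the axioms is harder
than reasoning about them exactly. Open cases are collected in
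Section~\ref{sec:remarks}.

A precedent for our results is the $\EXP$-completeness of implication for full
database dependencies \cite{CLM}. The difficulty specific to CI is that a
statement which acts on exponentially many conditioning sets also asserts
independences among the tape variables, and these may have unintended
consequences. We rule them out by an explicit counterexample. It uses the fact
that the intersection of two subspaces is a common information, as in
\cite{HRSV}.

\subsection*{Notation}
Juxtaposition denotes union, and we identify elements with singletons. For a
set function $h$ we put $h(A|C)=h(AC)-h(C)$. Ground sets and their subsets are
given as lists, numbers are written in binary, and hardness refers to
polynomial-time many-one reductions.

\section{Preliminaries on conditional independence inference}
\label{sec:prelim}

A \emph{CI statement} over a finite ground set $N$ is a triple $(A,B|C)$ of
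pairwise disjoint subsets of $N$. It is \emph{elementary} if $A$ and $B$ are
singletons. A \emph{semigraphoid} is a set of statements which contains all
$(A,\emptyset|C)$, is symmetric in $A$ and $B$, and satisfies
\begin{equation}\label{eq:S}\tag{S}
 (A,BD|C)\iff (A,B|C)\wedge(A,D|BC).
\end{equation}
The direction from right to left is called \emph{contraction}. The
\emph{intersection} and \emph{composition} axioms are, respectively,
\[
 (A,B|CD)\wedge(A,D|BC)\Rightarrow(A,BD|C),\qquad
 (A,B|C)\wedge(A,D|C)\Rightarrow(A,BD|C).
\]
A semigraphoid with intersection is a \emph{graphoid}, and one with composition
is \emph{compositional}.

\begin{definition}
The \emph{implication problem} of a class of semigraphoids asks, for a list
$\cL$ of statements and a statement $\sigma$ over $N$, whether every member of
the class over $N$ which contains $\cL$ also contains $\sigma$.
\end{definition}

By \eqref{eq:S}, each statement is equivalent to at most $|N|^2$ elementary
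ones, so $\cL$ may be taken elementary. For the classes defined by the above
axioms the problem lies in $\EXP$, since there are only $4^{|N|}$ statements to
which the axioms can be applied.

A function $h\colon 2^N\to\mathbb R$ is \emph{submodular} if
\[
 \Delta_h(A,B|C)=h(AC)+h(BC)-h(ABC)-h(C)\ge0
\]
for all statements. It \emph{satisfies} those statements for which equality
holds. They form a semigraphoid, because
$\Delta_h(A,BD|C)=\Delta_h(A,B|C)+\Delta_h(A,D|BC)$. Such semigraphoids are
called \emph{structural}; they are the ones described by structural imsets
\cite{Studeny}. A \emph{polymatroid} is a monotone submodular function with
$h(\emptyset)=0$. A linear inequality in the values of $h$ is of \emph{Shannon
type} if it holds for all polymatroids. All questions about submodular
functions and polymatroids in this paper are linear programs in $2^{|N|}$
unknowns, so they lie in $\EXP$.

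Suppose that each $u\in N$ is assigned a linear map on a finite-dimensional
vector space $\Omega$ over a field $\F$. Let $K_A$ be the common kernel of the
maps in $A$. Then $h(A)=\codim K_A$ is a polymatroid, which we call
\emph{$\F$-linear}. If $\F$ is finite and $\Omega$ carries the uniform
distribution, the maps are random variables whose entropy function is
proportional to $h$. They satisfy the same CI statements as $h$.

\section{Alternating machines as CI statements}
\label{sec:encoding}

\subsection{Alternating machines as tape programs}

\begin{definition}
A \emph{tape program} on $n$ cells consists of a finite set $\cP$ of
\emph{predicates}, some of which are declared \emph{axioms}, and a list of
\emph{rules}
\[
 \rho\colon\quad P\leftarrow (j,a);\ (Q_1,a_1),\dots,(Q_k,a_k),\qquad k\in\{1,2\}.
\]
Here the \emph{head} $P$ and the $Q_i$ are pairwise distinct predicates, $j$ is
a cell, and $a,a_i$ are bits. The $(Q_i,a_i)$ are the \emph{premises}. A tape
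$T\in\{0,1\}^n$ \emph{passes the guard} of $\rho$ if $T(j)=a$. In that case
$T^i$ denotes $T$ with cell $j$ set to $a_i$, and the pairs $(Q_i,T^i)$ are the
\emph{successors} of $(P,T)$ under $\rho$.

The \emph{true} pairs form the smallest set which contains $(P,T)$ whenever $P$
is an axiom, and whenever $T$ passes the guard of a rule with head $P$ under
which all successors are true. The other pairs are \emph{false}.
\end{definition}

\begin{lemma}\label{lem:program}
For every language in $\EXP$ there is a polynomial-time algorithm which turns a
word into a tape program, a pair $(P_0,T_0)$ and an integer $H$ with the
following properties. The word is in the language if and only if $(P_0,T_0)$ is
true, and every chain of successors starting at $(P_0,T_0)$ has at most $H$
members.
\end{lemma}

\begin{proof}
The language is accepted by an alternating machine in polynomial space
\cite{CKS}. We may assume that the machine has one binary tape, that its head
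moves in every step, and that a configuration has at most two transitions,
which lead to different states. A binary clock makes all computation paths halt
in exponential time, which provides $H$. The predicates are the pairs of a
state and a head position, and those with an accepting state are the axioms.
An existential state gets one rule for each transition. A universal state gets
one rule for each symbol read, with one premise per transition. The pair
$(P_0,T_0)$ is the initial configuration.
\end{proof}

\subsection{Dependencies and transfers}

We describe the encoding in an intermediate language which can be read in
semigraphoids, in polymatroids and in vector spaces.

\begin{definition}
A \emph{specification} on a set of variables is a list of \emph{dependencies}
$A\to u$, where $u\notin A$, and of \emph{transfers} $(B,U,B')$, where
$B\cap U=\emptyset$. A \emph{linear model} assigns linear maps on a common
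space $\Omega$ to the variables so that
\[
 K_A\subseteq K_u\ \text{ for each dependency},\qquad
 K_{B'}\subseteq K_B+K_U\ \text{ for each transfer}.
\]
\end{definition}

The second condition says that every vector on which $B'$ vanishes agrees on
$U$ with a vector on which $B$ vanishes.

Let $N$ consist of the variables, a new element $m$ for each transfer, and one
more element $z$. For $Au\subseteq N\sm z$ we read $A\to u$ as the statement
$(u,z|A)$, and as trivially valid if $u\in A$. The list $\cL$ of the
specification consists of
\begin{enumerate}[label=(\roman*)]
\item the statements $(u,N\sm uz\,|\,z)$ for all $u\ne z$,
\item the dependencies of the specification,
\item the statements $(B,U|m)$ and $B'\to m$ for each transfer.
\end{enumerate}
The \emph{defect} of a polymatroid $h$ on $N$ is the non-negative linear form
\[
 E(h)=\sum_{\text{dependencies}}h(u|A)
 +\sum_{\text{transfers}}\bigl(\Delta_h(B,U|m)+h(m|B')\bigr).
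\]

\begin{lemma}\label{lem:spec}
Let $(B,U,B')$ be a transfer of a specification, $u\in U$ and
$S\subseteq U\sm u$.
\begin{enumerate}[label=(\arabic*)]
\item In a semigraphoid containing $\cL$, the relation $A\to v$ is preserved
when $A$ is enlarged, and $A\to w$ and $Aw\to v$ imply $A\to v$. Moreover,
$BS\to u$ implies $B'S\to u$.
\item Every polymatroid satisfies $h(u|B'S)\le h(u|BS)+E(h)$.
\item Every linear model extends to a linear polymatroid $h$ on $N$ which
satisfies $\cL$ and has $E(h)=0$ and $h(z)=h(N)=\dim\Omega$. In particular
$\Delta_h(v,z|A)=h(v|A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Statement (i) yields $(v,N\sm Avz\,|\,Az)$. Contracting it with $(v,z|A)$
gives $(v,N\sm Av\,|\,A)$, and hence $(v,z|A')$ for all
$A\subseteq A'\subseteq N\sm vz$. Next, $(w,z|A)$ and $(v,z|Aw)$ contract to
$(vw,z|A)$, which implies $(v,z|A)$. Now suppose $BS\to u$. Then $(u,z|mBS)$
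holds, and $(B,U|m)$ yields $(u,B|mS)$. Contraction gives $mS\to u$. Since
$B'\to m$, the first two claims give $B'S\to u$.

(2) We have $h(u|B'S)\le h(m|B')+h(u|mS)$ and
\[
 h(u|mS)=h(u|mSB)+\Delta_h(u,B|mS)\le h(u|BS)+\Delta_h(B,U|m).
\]

(3) Assign the identity to $z$ and the quotient map with kernel $K_B+K_U$ to
$m$. Then $h(m|B')=0$ by the definition of a model, and
\[
 \Delta_h(B,U|m)=\codim K_B+\codim K_U-\codim(K_B\cap K_U)-\codim(K_B+K_U)=0.
\]
The remaining claims hold because $K_z=0$.
\end{proof}

\subsection{Tape programs as specifications}

Each cell $l$ gets two variables $X_l=\{x_l^0,x_l^1\}$. Let $X$ be the union of
the $X_l$, and represent a tape $T$ by the set
$[T]=\{x_l^{T(l)}:1\le l\le n\}$. Every predicate $P$ is itself a variable and
has a \emph{control variable} $c_P$. The truth of $(P,T)$ will correspond to
$c_P[T]\to P$.

\begin{definition}\label{def:spec}
The specification of a tape program consists of the following.
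\begin{enumerate}[label=(\alph*)]
\item For each axiom $P$, the dependency $c_P\to P$.
\item For each rule $\rho$ and premise $i$, new control variables
$c_{\rho i1},\dots,c_{\rho in}$, with the convention $c_{\rho i0}=c_{Q_i}$, and
the transfers
\[
 \bigl(c_{\rho i,l-1}\,x_l^{b'},\ \ (X\sm X_l)\,Q_i,\ \ c_{\rho il}\,x_l^{b}\bigr),
 \qquad 1\le l\le n.
\]
Here $(b',b)$ is $(a_i,a)$ if $l=j$, and it ranges over $(0,0)$ and $(1,1)$ if
$l\ne j$.
\item For each rule $\rho$, a new control variable $g_\rho$, the dependency
$g_\rho Q_1\cdots Q_k\to P$ and the transfer
$(g_\rho c_{\rho1n}\cdots c_{\rho kn},\ XP,\ c_P)$.
\end{enumerate}
\end{definition}

The specification has polynomial size. The transfers (b) sweep over the whole
tape although only one cell changes. This is what makes the counterexample
below possible. For a polymatroid $h$, put $e(P,T)=h(P\,|\,c_P[T])$.

\begin{lemma}\label{lem:derive}
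If $(P,T)$ is true, then $c_P[T]\to P$ belongs to every semigraphoid containing
$\cL$. For every polymatroid, $e(P,T)\le E(h)$ if $P$ is an axiom, and
\begin{equation}\label{eq:error}
 e(P,T)\le\sum_{i}e(Q_i,T^i)+(2n+2)E(h)
\end{equation}
if $T$ passes the guard of a rule with head $P$.
\end{lemma}

\begin{proof}
Axioms are covered by (a). Let $T$ pass the guard of $\rho$ and suppose
inductively that $c_{Q_i}[T^i]\to Q_i$ for all $i$. Apply
Lemma~\ref{lem:spec}(1) to the transfers (b) for $l=1,\dots,n$, with
$b'=T^i(l)$, $b=T(l)$, $u=Q_i$, and $S$ representing the current contents of the
other cells. The result is $c_{\rho in}[T]\to Q_i$. The dependency in (c) gives
$g_\rho c_{\rho1n}\cdots c_{\rho kn}[T]\to P$, and the transfer in (c) gives
$c_P[T]\to P$. This argument uses at most $2n+1$ transfers and one dependency.
Repeating it with Lemma~\ref{lem:spec}(2) and submodularity proves
\eqref{eq:error}.
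\end{proof}

Linear models are built from the following data.

\begin{definition}\label{def:label}
Let $V$ be a finite-dimensional vector space over $\F$. A \emph{labeling} of a
tape program consists of a finite set $\Lambda$, a tape $T_\lambda$ for each
$\lambda\in\Lambda$, and for each predicate $P$ a subset
$\Lambda_P\subseteq\Lambda$ with a map $t_P\colon\Lambda_P\to V$. We require:
\begin{enumerate}[label=(\roman*)]
\item $t_P=0$ if $P$ is an axiom.
\item If $\lambda\in\Lambda_P$ and $T_\lambda$ passes the guard of a rule with
head $P$, then there are $\lambda_i\in\Lambda_{Q_i}$ with
$T_{\lambda_i}=(T_\lambda)^i$ and $t_P(\lambda)=\sum_it_{Q_i}(\lambda_i)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:model}
Every labeling gives a linear model on $\Omega=(\F^\Lambda)^X\times V^{\cP}$ in
which $e(P,T_\lambda)>0$ whenever $t_P(\lambda)\ne0$.
\end{lemma}

\begin{proof}
Assign to each variable in $X\cup\cP$ the projection onto its coordinate. Each
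control variable is assigned a quotient map, so it suffices to give its kernel.
Let $\kappa_l(\lambda)\in(\F^\Lambda)^{X_l}$ be zero in the coordinate
$x_l^{T_\lambda(l)}$, and the standard basis vector $\mathbf e_\lambda$ in the
other coordinate. The kernel of $c_P$ consists of all vectors whose
$XP$-coordinates lie in the span of
\[
 v_P(\lambda)=\bigl(\kappa_1(\lambda),\dots,\kappa_n(\lambda);\,t_P(\lambda)\bigr),
 \qquad\lambda\in\Lambda_P.
\]
The dependencies (a) hold by (i). The vector $v_P(\lambda)$ vanishes on
$[T_\lambda]$, which proves the claim about $e(P,T_\lambda)$.

Fix a rule $\rho$ with head $P$. The kernel of $g_\rho$ is defined by the
equation $P=\sum_iQ_i$, so the dependency in (c) holds. Let
$\lambda\in\Lambda_P$. If $T_\lambda$ passes the guard, choose $\lambda_i$ as in
(ii) and put $s_i(\lambda)=t_{Q_i}(\lambda_i)$. Otherwise put
$\lambda_i=\lambda$, $s_1(\lambda)=t_P(\lambda)$ and $s_2(\lambda)=0$. In both
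cases $\sum_is_i(\lambda)=t_P(\lambda)$. For $0\le l\le n$ define
\[
 v_{il}(\lambda)=\bigl(\kappa_1(\lambda),\dots,\kappa_l(\lambda),
 \kappa_{l+1}(\lambda_i),\dots,\kappa_n(\lambda_i);\,s_i(\lambda)\bigr).
\]
Call $\lambda$ \emph{admissible at $l$} if $l\ge j$ or $T_\lambda$ passes the
guard. For $l\ge1$, the kernel of $c_{\rho il}$ consists of all vectors whose
$XQ_i$-coordinates lie in the span of the $v_{il}(\lambda)$ with $\lambda$
admissible at $l$. If $\lambda$ is admissible at $0$, then
$v_{i0}(\lambda)=v_{Q_i}(\lambda_i)$, which is a generator for
$c_{\rho i0}=c_{Q_i}$.

Consider a transfer (b), and a vector $\omega$ on which $c_{\rho il}$ and
$x_l^b$ vanish. Write its $XQ_i$-coordinates as
$\sum_\lambda\alpha_\lambda v_{il}(\lambda)$, with $\lambda$ admissible at $l$.
Its $x_l^b$-coordinate is
\[
 \sum_{\lambda:\,T_\lambda(l)\ne b}\alpha_\lambda\mathbf e_\lambda=0.
\]
Hence every $\lambda$ with $\alpha_\lambda\neq0$ has $T_\lambda(l)=b$. Such a
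$\lambda$ is admissible at $l-1$, because $b=a$ when $l=j$. It also satisfies
$T_{\lambda_i}(l)=b'$. Replace the $XQ_i$-coordinates of $\omega$ by
$\sum_\lambda\alpha_\lambda v_{i,l-1}(\lambda)$. This changes only the
$X_l$-coordinates, and $c_{\rho i,l-1}$ and $x_l^{b'}$ vanish on the new vector.
So the transfer holds.

Finally, let $c_P$ vanish on $\omega$, with $XP$-coordinates
$\sum_\lambda\alpha_\lambda v_P(\lambda)$. Replace each $Q_i$-coordinate by
$\sum_\lambda\alpha_\lambda s_i(\lambda)$. The new vector agrees with $\omega$ on
$XP$, and $g_\rho$ and all $c_{\rho in}$ vanish on it. So the transfer in (c)
holds.
\end{proof}

\section{Hardness of semigraphoid and Shannon inference}
\label{sec:hard}

\subsection{The implication problem}

\begin{theorem}\label{thm:main}
For every language in $\EXP$ there is a polynomial-time algorithm which turns a
word into a list $\cL$ of CI statements and an elementary statement $\sigma$
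such that:
\begin{enumerate}[label=(\arabic*)]
\item If the word is in the language, then $\sigma$ follows from $\cL$ by the
semigraphoid axioms.
\item If it is not, then for every field $\F$ there is an $\F$-linear
polymatroid which satisfies $\cL$ but not $\sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the program of Lemma~\ref{lem:program}, the list $\cL$ of its
specification, and $\sigma=(P_0,z\,|\,c_{P_0}[T_0])$. Part (1) is
Lemma~\ref{lem:derive}.

For (2), let $V=\F$ and $\Lambda=\Lambda_P=\{0,1\}^n\times\{0,1\}$. The label
$(T,\beta)$ has tape $T$. Put $t_P(T,\beta)=\beta$ if $(P,T)$ is false and
$t_P(T,\beta)=0$ otherwise. Suppose that $T$ passes the guard of a rule with head
$P$. If $t_P(T,\beta)=0$, take $\lambda_i=(T^i,0)$ for all $i$. Otherwise some
successor $(Q_i,T^i)$ is false. Take $\lambda_i=(T^i,1)$ for one such $i$, and a
label with second entry $0$ for the other premise, if there is one. So this is a
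labeling, and $t_{P_0}(T_0,1)=1$. Lemmas \ref{lem:model} and \ref{lem:spec}(3)
give the counterexample.
\end{proof}

\begin{corollary}\label{cor:sandwich}
Let $\F$ be a field. Every class of semigraphoids which contains the CI
structures of all $\F$-linear polymatroids has an $\EXP$-hard implication
problem. For the class of all semigraphoids and for the class of structural
semigraphoids, the problem is $\EXP$-complete. \qed
\end{corollary}

Taking $\F$ finite, we see that every calculus which is sound for discrete random
variables and includes the semigraphoid axioms has an $\EXP$-hard derivability
problem. This covers any combination of structural imsets, non-Shannon
inequalities and self-adhesivity \cite{BBS}.

\subsection{Unconditional inequalities}

Theorem~\ref{thm:main} concerns Shannon-type inequalities under equality
constraints. Moving the constraints into the inequality requires Lagrange
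multipliers. Iterating \eqref{eq:error} doubles the error exponentially often,
so the resulting multipliers are too long to write down. We repair this by
halving the error after every rule.

\begin{theorem}\label{thm:shannon}
Deciding whether a linear inequality with integer coefficients, given by its
non-zero terms, is of Shannon type is $\EXP$-complete. Hardness holds under the
promise that the inequality is either of Shannon type or violated by a linear
polymatroid over every field.
\end{theorem}

\begin{proof}
Modify the program of Lemma~\ref{lem:program} as follows. For each predicate $P$
add predicates $P^0,P^1,P^2$. Let $P^0$ replace $P$ as an axiom and as the head
of rules, leaving the premises unchanged. Add the rules
$P\leftarrow(1,a);(P^\theta,a)$ for $\theta=1,2$ and $a=0,1$. To the
specification of the modified program add, for each original $P$, a control
variable $g_P$, the dependencies $g_PP^0\to P^1$ and $g_PP^0\to P^2$, and the
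transfers
\begin{equation}\label{eq:split}
 (c_{P^0}\,g_P,\ XP^1,\ c_{P^1}),\qquad(c_{P^0}\,g_P\,P^1,\ XP^2,\ c_{P^2}).
\end{equation}
Let $E$ be the defect of this enlarged specification. The reduction outputs
\begin{equation}\label{eq:ineq}
 e(P_0,T_0)\le(3n+5)\,H\cdot E(h).
\end{equation}
Below, ``true'', ``false'' and ``successor'' refer to the original program.

Suppose that $(P_0,T_0)$ is true. For any polymatroid,
Lemma~\ref{lem:spec}(2) and the chain rule give
\[
 e(P^1,T)+e(P^2,T)\le h(P^1P^2\,|\,c_{P^0}g_P[T])+2E\le e(P^0,T)+4E.
\]
Apply \eqref{eq:error} to the new rule which has the smaller of the two terms on
the left as its premise. This yields
\[
 e(P,T)\le\tfrac12e(P^0,T)+(2n+4)E.
\]
If $P$ is an original axiom, it follows that $e(P,T)\le(3n+5)E$. If $T$ passes
the guard of an original rule with head $P$, then \eqref{eq:error} for $P^0$
gives
\[
 e(P,T)\le\max_ie(Q_i,T^i)+(3n+5)E.
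\]
Induction along a derivation of $(P_0,T_0)$, whose depth is at most $H$, proves
\eqref{eq:ineq}.

Suppose that $(P_0,T_0)$ is false. Let $V$ have a basis $\mathbf f_w$ indexed by
the words over $\{1,2\}$ of length at most $H$. Define linear maps by
$\iota_\theta\mathbf f_w=\mathbf f_{\theta w}$ for $|w|<H$, and by
$\pi_\theta\mathbf f_{\theta w}=\mathbf f_w$, with $\pi_\theta$ zero on the
other basis vectors. We grow a labeling of the modified program as a tree. The
root lies in $\Lambda_{P_0}$ and has tape $T_0$ and value
$\mathbf f_\emptyset$. A label in $\Lambda_P$ with $P$ original and value $t$
gets two children with the same tape,
\[
 \lambda^\theta\in\Lambda_{P^\theta}\cap\Lambda_{P^0},\qquad
 t_{P^\theta}(\lambda^\theta)=t,\qquad
 t_{P^0}(\lambda^\theta)=\iota_\theta t\qquad(\theta=1,2).
\]
For each rule with head $P^0$ whose guard this tape passes, $\lambda^\theta$ gets
one new child in $\Lambda_{Q_i}$ for each premise, with the successor tape. If
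$t\ne0$, one false successor receives the value $\iota_\theta t$. All other
children receive $0$. Inductively, non-zero values occur only at false pairs, so
the false successor exists and Definition~\ref{def:label}(i) holds. Each branch
follows a chain of successors. Hence the tree is finite and no word becomes
longer than $H$.

Extend the model of Lemma~\ref{lem:model} by defining the kernel of $g_P$
through the equations $P^1=\pi_1P^0$ and $P^2=\pi_2P^0$. The two new dependencies
hold. Let $c_{P^\theta}$ vanish on a vector with $XP^\theta$-coordinates
$\sum_\lambda\alpha_\lambda v_{P^\theta}(\lambda)$. Set its $P^0$-coordinate to
$\sum_\lambda\alpha_\lambda t_{P^0}(\lambda)$ and its $P^{3-\theta}$-coordinate
to $0$. Then $c_{P^0}$, $g_P$ and $P^{3-\theta}$ vanish on the result, so both
transfers \eqref{eq:split} hold. By Lemma~\ref{lem:spec}(3) we obtain a linear
polymatroid with $E(h)=0$ and $e(P_0,T_0)>0$, which violates \eqref{eq:ineq}.
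\end{proof}

\subsection{Extension problems}

The \emph{submodular extension problem} asks whether rational values, prescribed
on a list of sets, extend to a submodular function. The \emph{polymatroid
extension problem} asks the same for polymatroids. The \emph{polymatroid bound}
of a list of constraints $h(B|A)\le r$, with rational $r\geq 0$, is the supremum
of $h(N)$ over all polymatroids which satisfy them. In database terms, the
numbers $r$ are the logarithms of the degree bounds.

\begin{theorem}\label{thm:extension}
Both extension problems are $\EXP$-complete. So is deciding whether the
polymatroid bound is at least a given rational number.
\end{theorem}

\begin{proof}
Take $N$, $\cL$ and $\sigma=(P_0,z|C_0)$ from the proof of
Theorem~\ref{thm:main}. The counterexample $h_0$ constructed there has
$h_0(P_0|C_0)=1$ and total rank $D=2n\cdot2^{n+1}+|\cP|$. We do not know its
other values, so we pad them. Add elements $\alpha,\beta,\gamma$ for each
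statement $(A,B|C)$ of $\cL$, and two further elements $\gamma_0,\delta$. Let
$\Gamma$ be the set of new elements and $D'=|\Gamma|D$. Prescribe
\begin{gather*}
 h(\emptyset)=0,\quad h(z)=h(zP_0)=h(N)=D,\quad h(\Gamma)=D',\quad
 h(N\Gamma)=D+D',\\
 h(C_0\gamma_0)=D,\quad h(P_0C_0\gamma_0)=D+1,\\
 h(C\gamma)=D,\quad h(AC\alpha\gamma)=h(BC\beta\gamma)=2D,\quad
 h(ABC\alpha\beta\gamma)=3D,
\end{gather*}
where the last line is repeated for each statement of $\cL$.

If the word is not in the language, add to $h_0$ a modular function on $\Gamma$.
Give $\alpha$, $\beta$, $\gamma$ and $\gamma_0$ the weights $D-h_0(A|C)$,
$D-h_0(B|C)$, $D-h_0(C)$ and $D-h_0(C_0)$, and let $\delta$ bring the total to
$D'$. All weights are non-negative, so this is a polymatroid, and it has the
prescribed values.

Conversely, let $h$ be a submodular extension. It satisfies
$(N,\Gamma|\emptyset)$, and so $h(SS')=h(S)+h(S')$ for all $S\subseteq N$ and
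$S'\subseteq\Gamma$. The last line of values then says
$\Delta_h(A,B|C)+\Delta_h(\alpha,\beta|\gamma)=0$, so $h$ satisfies $\cL$.
However,
\[
 \Delta_h(\sigma)=h(P_0|C_0)-h(P_0|zC_0)\ge1-h(P_0|z)=1.
\]
Hence the word is not in the language. Since $\EXP$ is closed under complement,
both extension problems are hard.

Write $M=N\Gamma$, and replace each prescription $h(S)=r_S$ by the constraints
$h(S)\le r_S$ and $h(M|S)\le r_M-r_S$. The polymatroid bound of these
constraints is at least $r_M$ exactly when a polymatroid extension exists.
\end{proof}

\section{Hardness of graphoid inference}
\label{sec:graphoids}

The counterexamples above contain functional dependencies and need not satisfy
intersection or composition. For these axioms we use a different encoding.

\begin{theorem}\label{thm:graphoid}
For every language in $\EXP$ there is a polynomial-time algorithm which turns a
word into $\cL$ and $\sigma$ such that:
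\begin{enumerate}[label=(\arabic*)]
\item If the word is in the language, then $\sigma$ follows from $\cL$ by the
semigraphoid axioms and composition.
\item If it is not, then some compositional graphoid contains $\cL$ but not
$\sigma$.
\end{enumerate}
The same holds with intersection in place of composition in (1). Hence
implication is $\EXP$-complete for graphoids, for compositional semigraphoids
and for compositional graphoids.
\end{theorem}

We view CI statements as faces of a cube, as in \cite{BoegeKahle}. For $v\in A$,
the \emph{$v$-blocks} of $(A,B|C)$ are the intervals $[CA',CA'B]$ with
$A'\subseteq A\sm v$, in the cube of subsets of $N\sm v$. For $v\in B$ they are
defined symmetrically. Given a list $\mathcal S$ of statements, an edge of this
cube is \emph{$v$-flat} if it lies in a $v$-block of a member of $\mathcal S$.

\begin{lemma}\label{lem:cubes}
Suppose that, for every $v$, each connected component of the graph of $v$-flat
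edges is an interval together with all its edges. Then the statements whose
blocks consist of flat edges form a compositional graphoid containing
$\mathcal S$.
\end{lemma}

\begin{proof}
The edge $\{K,Kw\}$ is $v$-flat if and only if $\{K,Kv\}$ is $w$-flat. So it
suffices to test the $v$-blocks of $(A,B|C)$ for $v\in A$. The forward direction
of \eqref{eq:S} passes to subintervals. In contraction, intersection and
composition, fix $v\in A$ and $A'\subseteq A\sm v$. The corresponding blocks of
the two antecedents share a vertex, and the smallest interval containing both is
$[CA',CA'BD]$. By hypothesis all its edges are $v$-flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphoid}]
Start from the program of Lemma~\ref{lem:program}. Now let $X$ have one element
for each cell, and regard tapes as subsets of $X$. For $x\in X$ write
$x^1=\{x\}$ and $x^0=\emptyset$. Replace each axiom $P$ by the \emph{fact} that
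$(P,\emptyset)$ is true and the rules $P\leftarrow(x,1);(P,0)$ for $x\in X$. This
does not change the true pairs, and it is harmless here that a head is its own
premise.

The ground set consists of $X$, an element $z$ and a set $Y$. The set $Y$
contains the predicates, an element $d_\rho$ for each rule, and elements $c_\pi$
and $w_\pi$ for each occurrence $\pi$ of a premise in a rule. Let $W_\rho$ be the
set of all $w_\pi$ from the rule $\rho$, and let $W_x$ be the union of the
$W_\rho$ over the rules on the cell $x$. We use four kinds of \emph{steps}
$B\leadsto G$, some of which carry a test:
\begin{itemize}
\item $Q\leadsto\{c_\pi:\pi\text{ has predicate }Q\}$ for each predicate $Q$;
\item $c_\pi\leadsto w_\pi$ with test $x=a'$, if $\pi=(Q,a')$ occurs in a rule
on $x$;
\item $W_\rho\leadsto d_\rho$ with test $x=a$, if $\rho$ has guard $(x,a)$;
\item $d_\rho\leadsto P$, if $\rho$ has head $P$.
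\end{itemize}
The intervals $[B,BG]$ of the steps are pairwise disjoint. The only members of
these intervals which consist of elements $w_\pi$ alone are the non-empty sets
$W_\rho$.

For each step, $\cL$ contains $(G,zX|B)$ if there is no test, and
$(G,z(X\sm x)\,|\,Bx^a)$ if the test is $x=a$. It also contains
$(z,P|\emptyset)$ for each fact, and the statements
\begin{align}
 &(x,\,W_x(X\sm x)\,|\,\emptyset)&&\text{for each }x\in X,\tag{W}\label{eq:W}\\
 &(xd_\rho,\,X\sm x\,|\,W_\rho)&&\text{for each rule $\rho$ on $x$}.\tag{D}\label{eq:D}
\end{align}
Put $\sigma=(z,P_0|T_0)$.

For a tape $T$, define $Y(T)\subseteq Y$ as follows. It contains $P$ if $(P,T)$
is true. For $\pi=(Q,a')$ in a rule on $x$, it contains $c_\pi$ if $(Q,T)$ is
true, and $w_\pi$ if $(Q,(T\sm x)x^{a'})$ is true. It contains $d_\rho$ if $T$
passes the guard of $\rho$ and $W_\rho\subseteq Y(T)$. Thus $Y(T)$ is closed
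under the steps whose test $T$ passes, and $Y(T)\cap W_x$ does not depend on
whether $x\in T$.

(1) Suppose that $T$ passes the test of a step $B\leadsto G$, if there is one,
and that $(z,v|T)$ has been derived for all $v\in B$. Composition gives
$(z,B|T)$. The statement of the step gives $(z,G|BT)$, and contraction gives
$(z,G|T)$. Next let $w\in W_x$ and $x\notin T$. Then \eqref{eq:W} yields
$(w,x|T)$. So each of $(z,w|T)$ and $(z,w|Tx)$ implies $(w,zx|T)$, by composition
and contraction respectively, and hence each implies the other. By induction on
the derivation of a true pair $(P,T)$, we obtain $(z,P|T)$.

(2) Let $\mathcal S$ consist of $\cL$ and, for all $T$ and $x$, the statements
\begin{align}
 &(z,\,Y(T)\,|\,T),\tag{F}\label{eq:F}\\
 &(x,\,Y(T)\cap W_x\,|\,z(T\sm x)).\tag{G}\label{eq:G}
\end{align}
The facts are special cases of \eqref{eq:F}. We check the hypothesis of
Lemma~\ref{lem:cubes} for each kind of $v$. The \emph{$Y$-part} of a vertex is its
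intersection with $Y$.

\emph{Case $v=z$.} Every block has a fixed tape $T$. The blocks of the steps are
pairwise disjoint. If one of them meets the block $[T,TY(T)]$ of \eqref{eq:F},
then $B\subseteq Y(T)$ and $T$ passes the test. So $G\subseteq Y(T)$, and the
block lies inside $[T,TY(T)]$.

\emph{Case $v\in Y$.} The blocks of the steps have distinct fixed $Y$-parts, and
they are free in $z$ and in all untested cells. The blocks of \eqref{eq:F} are
edges in direction $z$, so each lies inside any step block which it meets.
Further blocks occur only in two situations.

If $v=d_\rho$ and the guard of $\rho$ is $(x,a)$, then \eqref{eq:D} gives two
blocks. The one with $x=a$ lies inside the step block. The other meets no other
block, since $d_\rho\in Y(T)$ requires the guard.

If $v\in W_x$, then \eqref{eq:W} and \eqref{eq:G} give edges in direction $x$.
Their $Y$-part $S$ is contained in $W_x$, so they miss the step block of $v$. If
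$Sv\subseteq Y(T)$, then two such edges and two edges of \eqref{eq:F} form a full
square in the directions $x$ and $z$. Otherwise only the edge from \eqref{eq:W}
is present, and it is isolated.

\emph{Case $v\in X$.} The steps which do not test $v$ give pairwise disjoint
blocks, each with $z$ and the tape fixed. The remaining blocks are:
\begin{enumerate}[label=(\alph*)]
\item the interval $[\emptyset,W_v(X\sm v)]$, from \eqref{eq:W};
\item for $x\ne v$, edges in direction $x$, without $z$ and with $Y$-part
$S\subseteq W_x$, from \eqref{eq:W};
\item for each rule $\rho$ on $x\ne v$, squares in the directions $x$ and
$d_\rho$, without $z$ and with lower $Y$-part $W_\rho$, from \eqref{eq:D};
\item for each rule $\rho$ on $v$, two blocks free in $X\sm v$, without $z$ and
with $Y$-parts $W_\rho$ and $W_\rho d_\rho$, from \eqref{eq:D};
\item for each tape, one block with $z$ present and $Y$-parts inside $W_v$, from
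\eqref{eq:G}.
\end{enumerate}
The edges (b) with $S=\emptyset$ and the blocks (d) with $Y$-part $W_\rho$ lie
inside (a). The edges (b) with $S=W_\rho$ lie inside the squares (c), and so do
the $z$-free blocks of the step $W_\rho\leadsto d_\rho$. There are no other
overlaps. Indeed, the sets $W_x$ are pairwise disjoint, and for a rule $\rho$ on
$v$ the step $W_\rho\leadsto d_\rho$ tests $v$ and contributes no block.

Lemma~\ref{lem:cubes} now gives a compositional graphoid containing $\cL$. The
only $z$-blocks through the vertex $T_0$ come from \eqref{eq:F}, because every
step has $B\ne\emptyset$. So this graphoid contains $\sigma$ only if $(P_0,T_0)$
is true.

Finally, the duality $(A,B|C)\mapsto(A,B\,|\,N\sm ABC)$ preserves the
semigraphoid axioms and exchanges composition with intersection. Applying it to
$\cL$ and $\sigma$ proves the second version.
\end{proof}

\section{Gaussian implication and a question of Boege}
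\label{sec:gauss}

A regular Gaussian distribution with positive-definite covariance matrix
$\Sigma$ satisfies $(i,j|K)$ if and only if $\det\Sigma_{iK,jK}=0$. In
particular $(i,j|\emptyset)$ means $\Sigma_{ij}=0$, and $(i,j|k)$ means
$\Sigma_{ij}=\Sigma_{ik}\Sigma_{kj}/\Sigma_{kk}$. These distributions satisfy
intersection and composition, and their CI structures are structural
\cite{Studeny,LM}.

Let $\forall\mathbb R$ be the class of complements of the problems which reduce
to the existential theory of the reals. We use the following results of
\cite[Sections 3 and 5]{Boege}. Deciding whether a formula
$\bigwedge\cL\Rightarrow\bigvee\mathcal M$ in elementary statements is valid for
regular Gaussians lies in $\forall\mathbb R$. It is $\forall\mathbb R$-hard for
formulas whose conditioning sets have size at most three in $\cL$ and are empty
in $\mathcal M$. Section~6.4 of that paper asks for a reduction with bounded
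$|\mathcal M|$.

\begin{theorem}\label{thm:gauss}
The implication problem for regular Gaussians is $\forall\mathbb R$-complete with
a single consequent, even for elementary statements with conditioning sets of
size at most three.
\end{theorem}

\begin{proof}
Let $\mathcal M=\{(a_t,b_t|\emptyset):1\le t\le k\}$. Add variables
$v_1,\dots,v_{2k}$, and enlarge $\cL$ to $\cL'$ by the statements
\[
 (v_{2t-1},b_t|a_t),\quad(v_{2t-1},v_{2t}|b_t)\quad(1\le t\le k),\qquad
 (v_1,v_{s+1}|v_s)\quad(2\le s<2k).
\]
Under these statements, $\Sigma_{v_1v_{2k}}$ is a positive multiple of
\begin{equation}\label{eq:product}
 \prod_{t=1}^{k}\Sigma_{v_{2t-1}a_t}\Sigma_{a_tb_t}\Sigma_{b_tv_{2t}}\cdot
 \prod_{t=1}^{k-1}\Sigma_{v_{2t}v_{2t+1}}.
\end{equation}
So if the given formula is valid, then $\cL'$ implies $(v_1,v_{2k}|\emptyset)$.

Conversely, extend a counterexample to the given formula as follows. The new
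diagonal entries are $1$, and the new entries which appear in
\eqref{eq:product} are $\varepsilon>0$. The new statements, in the order listed,
then determine $\Sigma_{v_{2t-1}b_t}$, $\Sigma_{v_{2t-1}v_{2t}}$ and
$\Sigma_{v_1v_{s+1}}$. All other new entries are $0$. The new off-diagonal
entries tend to zero with $\varepsilon$, so the matrix is positive-definite for
small $\varepsilon$. It satisfies $\cL'$, and \eqref{eq:product} does not vanish.
\end{proof}

\section{Remarks}
\label{sec:remarks}

\subsection{Certificates and memory}
A derivation from the axioms, or a non-negative combination of basic Shannon
inequalities, can be checked in time polynomial in its length. Our theorems show
that, unless $\mathbf{NP}=\EXP$, no proof system has polynomial-size proofs for
all semigraphoid implications, all graphoid implications or all Shannon-type
inequalities. Unless $\PSPACE=\EXP$, none of these can be decided in polynomial
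space.

\subsection{Positive distributions}
The counterexamples of Section~\ref{sec:graphoids} are combinatorial, and we do
not know whether they can be realized by random variables. So
Theorem~\ref{thm:graphoid} is less robust than Corollary~\ref{cor:sandwich}.

\begin{question}
Is every calculus which includes the graphoid axioms and is sound for strictly
positive discrete distributions $\EXP$-hard?
\end{question}

\subsection{Gaussoids}
Gaussoids \cite{LM} are the compositional graphoids which also satisfy weak
transitivity, an axiom with a disjunctive conclusion. Their implication problem
lies in $\mathbf{coNEXPTIME}$. Our counterexamples need not be weakly transitive,
so this case is not covered by Theorem~\ref{thm:graphoid}.

\begin{question}
Is the implication problem for gaussoids $\mathbf{coNEXPTIME}$-complete?
\end{question}

\end{document}
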